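\documentclass[envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\code}{\mathsf{code}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\pagestyle{plain}
\title{Dynamic Isomorphism of Graphs of Bounded Treewidth in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Equality of strings can be maintained in polylogarithmic time under concatenation
and splitting. We prove an analogous result for isomorphism of graphs of bounded
treewidth. For every fixed $k$, we give a deterministic data structure for an
$n$-vertex graph of treewidth at most $k$ that supports edge insertions, edge
deletions, and isomorphism tests between connected components in amortized time
$O(\log^{10} n)$. Within the same bound it decides whether an automorphism maps one
given vertex to another. The proof constructs an isomorphism-invariant hierarchy of
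logarithmic depth in which an update changes the level of only $O(\log^3 n)$
vertices. Each part of the hierarchy resembles a path or a cycle, and can therefore
be encoded by dynamic strings.
\end{abstract}

\section{Introduction}

The static isomorphism problem for graphs of bounded treewidth is well understood.
Bodlaender~\cite{Bod90} solved it in polynomial time, Lokshtanov et al.~\cite{LPPS17}
showed that it is fixed-parameter tractable, and Elberfeld and Schweitzer~\cite{ES17}
placed it in logarithmic space. In this paper the graphs change by insertions and
deletions of edges, and we want to know after each change whether they are isomorphic.

For strings, the corresponding problem was solved by Mehlhorn, Sundar and
Uhrig~\cite{MSU97} with polylogarithmic time per operation. Reif and Tate~\cite{RT94}
applied randomized dynamic tree contraction to canonical forms of trees. In the
parallel setting of dynamic complexity, where an update may take polynomial work,
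isomorphism belongs to DynFO for trees~\cite{Ete98} and for planar
graphs~\cite{DKTVZ26}. We know of no published algorithm with sublinear update time
for isomorphism of graphs of bounded treewidth.

Tree decompositions themselves can be maintained efficiently. Korhonen et
al.~\cite{KMNPS23} achieved subpolynomial amortized update time, and
Korhonen~\cite{Kor25} improved this to $O(\log n)$. These structures maintain every
property expressible in monadic second-order logic (MSO), but isomorphism is not such
a property. Moreover, the decomposition depends on the history of updates, so
isomorphic graphs may receive unrelated decompositions. Datta et al.~\cite{DKTVZ26}
single out the maintenance of invariant decompositions as a major obstacle to dynamic
isomorphism for bounded treewidth. They work in DynFO; we overcome the obstacle for
sequential update time. For every fixed bound $k$ on the treewidth, we show that
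\begin{itemize}
\item there is an isomorphism-invariant hierarchy of $O(\log n)$ levels, with clusters
of bounded neighbourhood, in which an edge update changes the level of $O(\log^3 n)$
vertices (Lemmas~\ref{lem:cluster} and~\ref{lem:update}), and
\item isomorphism and automorphism orbits can be maintained deterministically in
amortized time $O(\log^{10} n)$ per operation (Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}).
\end{itemize}
The exponent is independent of $k$ and is not optimized. The hidden constants come
from Ramsey's theorem and are very large.

At level $i$ we remove the vertices that lie in the middle of a tube-shaped subgraph
with at most $2^i$ vertices. This rule refers to the input graph, and not to the
result of earlier contractions, so a change cannot multiply from level to level. The
main structural result says that every connected piece removed at one level is close
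to a path or a cycle. We describe such a piece by a string, and record a name for this
string on the neighbourhood of the piece.

Testing isomorphism by invariant reductions that are recorded in labels goes back to
Hopcroft and Wong~\cite{HW74} and to tree contraction~\cite{MR91}. Reducing a graph of
bounded treewidth in logarithmically many rounds, without invariance, is due to
Bodlaender and Hagerup~\cite{BH98}. Lohrey, Maneth and Peternek~\cite{LMP15} keep
canonical forms of trees in compressed form and sort them by binary search over
equality tests; we compare our strings in the same way.

\section{Preliminaries}

Fix $k\ge1$. Throughout, $G=(V,E(G))$ is a simple graph with $n$ vertices and treewidth
at most $k$. Constants in $O(\cdot)$ depend only on $k$. We use a RAM with words of
$O(\log n)$ bits.

For $X\subseteq V$, let $N(X)$ be the set of vertices outside $X$ with a neighbour in
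$X$, and let $N[X]=X\cup N(X)$. The function $|N(\cdot)|$ is submodular. A set is
\emph{connected} if it is nonempty and induces a connected graph. A set \emph{touches}
$X$ if it meets $N[X]$. We often use the following fact without mention: a connected
set that touches $X$ is contained in $X$ or meets $N(X)$.

Let $K=4k$. A \emph{region} is a connected set $X$ with $|N(X)|\le K$. A set is
\emph{$(\lambda,W)$-small} if it is contained in $N[Y]$ for some $Y$ with
$|N(Y)|\le\lambda$ and $|Y|\le\lambda W$. When $W$ is understood, \emph{small} means
$(O(1),W)$-small. A statement about small sets holds for each fixed $\lambda$, with
constants depending on $\lambda$. A union of $O(1)$ small sets is small.

\begin{lemma}\label{lem:cover}
If $M$ is small, then so is the union of the sets $N[X]$, taken over all regions $X$
of size $O(W)$ that meet $M$.
\end{lemma}

\begin{proof}
Let $M\subseteq N[Y]$ as in the definition. Each of the regions lies in $Y$ or contains
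a vertex of $N(Y)$. So it suffices to show that a family of regions with a common
vertex has a subfamily of size $O(1)$ with the same union.

Take a minimal such subfamily $X_1,\dots,X_t$ and enumerate each $N(X_a)$. Colour a
pair $a<b$ by the positions of $N(X_a)$ that lie in $X_b$, together with the positions
of $N(X_b)$ that lie in $X_a$. If $t$ is large, there is a monochromatic triple
$a<b<c$. By minimality $X_b\not\subseteq X_a\cup X_c$, so $X_b$ contains some
$x\in N(X_a\cup X_c)$. If $x\in N(X_a)$, the pairs $(a,b)$ and $(a,c)$ give $x\in X_c$.
If $x\in N(X_c)$, the pairs $(b,c)$ and $(a,c)$ give $x\in X_a$. Both are
contradictions.
\qed
\end{proof}

We need three known results. The first is Korhonen's theorem
\cite[Theorem~1.1]{Kor25}, applied to the dynamic program for MSO
optimization~\cite{ALS91}. Each unary predicate is represented by the neighbourhood of
one extra vertex, which keeps the treewidth bounded.

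\begin{proposition}\label{prop:mso}
Fix an MSO formula $\varphi(z,X)$ over graphs with $O(1)$ unary predicates. There is a
deterministic data structure for graphs of treewidth at most $k$ that is initialized
on the edgeless graph in time $O(n)$ and changes an edge, or the value of a predicate
at a vertex, in amortized time $O(\log n)$. It reports whether some pair $(z,X)$
satisfies $\varphi$. If so, it reports the minimum and the maximum of $|X|$ over these
pairs, each with a corresponding vertex $z$.
\end{proposition}

We call this structure the \emph{oracle}. Parameters are passed to it as predicates.
Solutions $z$ are listed by repeating a query and excluding earlier answers.

\begin{proposition}[\cite{MSU97}]\label{prop:strings}
A family of strings can be maintained deterministically under creation of one-letter
strings, concatenation, splitting, and equality tests. The operations do not destroy
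their arguments. If all lengths and the number of operations are $n^{O(1)}$, each
operation takes time $O(\log^2 n\log^* n)$.
\end{proposition}

Binary search then finds the first mismatch of two strings in time
$O(\log^3 n\log^* n)$.

An \emph{$R$-fat claw} in a graph consists of a connected set $B$ and three paths that
start in $B$, have pairwise distance at least $R$, and end at distance at least $R$
from $B$. The next result is the case $K_{1,3}$ of the theorem of Georgakopoulos and
Papasoglu on fat star minors.

\begin{proposition}[\cite{GP23}]\label{prop:fat}
For every $R$ there is an $a$ with the following property. If a finite connected graph
$\Gamma$ has no $R$-fat claw, then there are a path or cycle $\mathcal P$ and a map
$f\colon V(\Gamma)\to V(\mathcal P)$ such that
$d_\Gamma(x,y)/a-a\le d_{\mathcal P}(f(x),f(y))\le a\,d_\Gamma(x,y)+a$ for all $x,y$,
and every vertex of $\mathcal P$ is within distance $a$ of the image of $f$.
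\end{proposition}

\section{An Invariant Hierarchy}

\subsection{Tubes}

A \emph{tube} of length $m$ and width $c\ge0$ consists of vertex sets
$A,S_0,\dots,S_m$ and $X(a,b)$ for $0\le a<b\le m$. We call $X_j=X(j-1,j)$ its
\emph{slabs} and $X(0,m)$ its \emph{body}. We require:
\begin{enumerate}
\item The sets $A,S_0,\dots,S_m,X_1,\dots,X_m$ are pairwise disjoint, $|S_j|=c$ for all
$j$, and $|A|+c\le k$.
\item $N(X(a,b))=A\cup S_a\cup S_b$.
\item $X(a,b)\subseteq X(a',b')$ if $a'\le a<b\le b'$, and
$X(a,b)\cap X(a',b')=\emptyset$ if $b\le a'$.
\item The slabs are connected. If $c>0$, every $X(a,b)$ is connected. If $c=0$, then
$X(a,b)=X_{a+1}\cup\dots\cup X_b$.
\item For each $j$ there are $c$ disjoint paths from $S_{j-1}$ to $S_j$ whose inner
vertices lie in $X_j$.
\end{enumerate}
It follows that $S_j\subseteq X(a,b)$ for $a<j<b$. The paths in the last item
concatenate to $c$ disjoint paths, the \emph{wires}. A tube of width $0$ is just a list
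of components of $G-A$ with neighbourhood $A$.

\begin{lemma}\label{lem:tube}
For every $m$ there is a $t=t(k,m)$ such that, for every set $M$ of at least $t$
vertices, some tube of length $m$ has a vertex of $M$ in every slab.
\end{lemma}

\begin{proof}
Below, ``long'' and ``many'' refer to quantities that tend to infinity with $t$. The
elimination forest of an elimination ordering of width at most $k$ has the following
property: the set $D_v$ of descendants of $v$, including $v$, is connected, and
$N(D_v)$ consists of at most $k$ ancestors of $v$. For a child $w$ of $v$ we have
$N(D_w)\subseteq N(D_v)\cup\{v\}$. So if $D_w$ meets $M$ for many siblings $w$, or for
many roots $w$, we obtain a tube of width $0$.

Otherwise, always following the child with the most descendants in $M$ yields a long
chain $D_1\subset\dots\subset D_\ell$ in which $|N(D_j)|\le q$ for $q=k$ and every
$D_{j+1}\setminus D_j$ meets $M$. From now on the $D_j$ need not be connected. Split
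the chain into many long blocks. If, for every block, some set $D$ between its first
and last member has $|N(D)|<q$, these sets form a long chain for $q-1$, and we repeat.
Otherwise we keep a block without such a set. Thus we may assume that $|N(D_j)|=q$ for
all $j$, and that $|N(D)|\ge q$ whenever $D_1\subseteq D\subseteq D_\ell$.

By the sunflower lemma we pass to a long subchain with $N(D_j)=A_0\cup S_j$, where
$A_0$ and the $S_j$ are pairwise disjoint. By Menger's theorem there are $q$ disjoint
paths from $N(D_1)$ to $N(D_\ell)$. Each meets every $N(D_j)$, and hence does so exactly
once. Call those that avoid $A_0$ wires. Put $V(a,b)=D_b\setminus N[D_a]$. Then
$N(V(a,b))\subseteq A_0\cup S_a\cup S_b$, and the part of a wire strictly between $S_a$
and $S_b$ lies in $V(a,b)$. After we discard every second set of the chain, these parts
are nonempty and every $V(j,j+1)$ contains a vertex $y_j\in M$.

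Colour a pair $a<b$ by the partition of the wires according to the components of
$V(a,b)$, together with the neighbours in $A_0$ of each component that contains a wire.
By Ramsey's theorem we may assume that all pairs have the same colour. Discard the
first and the last set. For a class $\omega$ of wires, let $X_\omega(a,b)$ be its
component in $V(a,b)$. This component has no neighbour in $S_a$ on a wire outside
$\omega$, since that wire would be connected to $\omega$ in $V(a-1,b)$. The same holds
for $S_b$. Hence the sets $X_\omega(a,b)$ form a tube.

The component of $y_j$ in $V(j-1,j+2)$ either equals some $X_\omega(j-1,j+2)$ or avoids
$S_j\cup S_{j+1}$. In the second case it lies in $V(j,j+1)$ and has all its neighbours
in $A_0$. So there are $m$ indices $j$, at least three apart, that give the same
$\omega$ or the same neighbourhood in $A_0$. Either case yields the required tube.
\qed
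\end{proof}

\begin{corollary}\label{cor:tube}
If $M$ is $(\lambda,W)$-small and $|M|$ is large enough in terms of $k,\lambda,m$, then
the tube in Lemma~\ref{lem:tube} can be chosen with a body of size at most $W$.
\end{corollary}

\begin{proof}
Let $M\subseteq N[Y]$ as in the definition, with $\lambda$ a positive integer. Take a
tube of length $2\lambda m$ for $M\cap Y$ and split it into $2\lambda$ tubes with
disjoint bodies. At least $\lambda$ of the bodies avoid $N(Y)$ and therefore lie in
$Y$. One of these has size at most $W$.
\qed
\end{proof}

\subsection{Safe Vertices}

Let $h=\lceil\log_2 n\rceil$. Fix a \emph{level} $i\in\{0,\dots,h\}$ and put $W=2^i$. A
region is \emph{light} if it has at most $W$ vertices, and \emph{heavy} otherwise. A
\emph{wall} is a vertex that lies in no light region. Let $\Omega_i$ be the set of
walls. Put $m=2K+5$ and $p=K+3$. A set $I$ is a \emph{safe region} at level $i$ if it
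is one at a smaller level, or if one of the following holds:
\begin{description}
\item[(S1)] $I$ is the slab $X_p$ of a tube of length $m$ whose body is contained in a
light region.
\item[(S2)] $I$ is a component of $G-\Omega_i$ with $|I|\le W$ and $|N(I)|\le k$.
Moreover, $N(I)=\emptyset$ or at least $K+1$ components of $G-\Omega_i$ have
neighbourhood $N(I)$.
\end{description}
A vertex is \emph{safe} if it lies in a safe region. Let $\Theta_i$ be the set of unsafe
vertices, and put $\Omega_{-1}=\Theta_{-1}=V$. Both sequences of sets decrease, and
$\Omega_i\subseteq\Theta_i$.

\begin{lemma}\label{lem:sparse}
A small set contains $O(1)$ vertices of $\Theta_i$, and $O(1)$ vertices of
$\Theta_{i-1}$.
\end{lemma}

\begin{proof}
Suppose it contains many vertices of $\Theta_i$. Corollary~\ref{cor:tube} gives a tube
of length $m+K$, with a body of size at most $W$ and an unsafe vertex in every slab. If
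$c>0$, the body is a light region and (S1) applies. So let $c=0$. The slabs are light
regions and hence contain no walls. If $A\subseteq\Omega_i$, then (S2) applies.
Otherwise a light region $X$ meets $A$. It touches all slabs, and at most $K$ slabs
meet $N(X)$. So $X$ contains $m$ slabs and (S1) applies. In each case some slab is safe,
a contradiction. The claim for $\Theta_{i-1}$ follows because a $(\lambda,W)$-small set
is $(2\lambda,W/2)$-small; for $i=0$ it is trivial.
\qed
\end{proof}

For every safe region $I$ we fix a reason for its safety and define an \emph{envelope}
$I^*$. In case (S1) with $c>0$ let $I^*=X(1,m-1)$. Otherwise let $I^*=I$. Then $I^*$ is
a light region with $|N(I^*)|\le2k$. Every wall in $N(I^*)$ lies in $N(I)$, because
$S_1$ and $S_{m-1}$ lie in a light region. The next lemma is the reason for our
definition of safety: a safe region can be absorbed at no cost in boundary size.

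\begin{lemma}\label{lem:absorb}
Let $U$ be a region that touches a safe region $I$, with $U\not\subseteq I^*$. Then
there is a region $U'$ such that
\[
U\cup I\subseteq U'\subseteq U\cup I^*,\qquad |N(U')|\le|N(U)|,\qquad
N(U')\setminus N(U)\subseteq N(I)\cap I^*.
\]
\end{lemma}

\begin{proof}
If $U$ touches $K+1$ disjoint connected sets, then one of them avoids $N(U)$ and so lies
in $U$. Suppose first that $I^*=I$. Then $U$ meets $N(I)$, so it touches $K+1$ disjoint
connected sets with neighbourhood $N(I)$. Hence $N(I)\subseteq N[U]$, and we take
$U'=U\cup I$.

Now let $c>0$. Take a shortest path in $U$ from $N[I]$ to
$N(I^*)=A\cup S_1\cup S_{m-1}$. By symmetry, assume that it ends in $A\cup S_1$. If it
ends in $A$, then $U$ touches every slab. Otherwise it avoids $A\cup S_{m-1}$. Then, for
$2\le j<p$, it can leave $N[X(j,m-1)]$ only through $S_j$. In both cases $U$ touches the
$K+1$ slabs $X_2,\dots,X_{p-1}$, so it contains one of them, say $X_j$. Put
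$U'=U\cup X(j-1,p)$.

Since $A\cup S_{j-1}\cup S_j\subseteq N[U]$, every $s\in N(U')\setminus N(U)$ lies in
$S_p\setminus N[U]$, and $S_p\subseteq N(I)\cap I^*$. Follow the wire from $S_j$ to $s$.
Its last vertex in $N[U]$ belongs to $N(U)\cap X(j-1,p)$, and so to
$N(U)\setminus N(U')$. The wires are disjoint, so $|N(U')|\le|N(U)|$.
\qed
\end{proof}

\subsection{The Shape of a Safe Component}

Let $C$ be a component of $G-\Theta_i$. A \emph{step} is an edge of $G[C]$, or a path
of $G[C]$ that is contained in a light region. Let $\Gamma$ be the graph on $C$ in which
the two ends of every step are adjacent, and let $d$ be its metric. In this subsection
distances and diameters refer to $d$, whereas connectedness and $N(\cdot)$ still refer
to $G$. A connected subset of $C$ is \emph{long} if its diameter is at least $2$. No
light region contains a long set.

\begin{lemma}\label{lem:metric}
If $Y\subseteq C$ has diameter $O(1)$, then $N[Y]$ is small. If $Y\subseteq C$ is
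connected and small, then it has diameter $O(1)$.
\end{lemma}

\begin{proof}
Every vertex of $C$ lies in a light region, so the first claim follows from $O(1)$
applications of Lemma~\ref{lem:cover}. If the second claim fails, a path in $Y$ has many
vertices at pairwise distance at least $2$. Apply Corollary~\ref{cor:tube} to these
vertices, with length $2k+2$. Deleting the neighbours of the body cuts the path into at
most $2k+1$ subpaths. One of them lies in the body and joins chosen vertices from two
different slabs. This is impossible for $c=0$. For $c>0$ the subpath is a step, which
contradicts the choice of the vertices.
\qed
\end{proof}

\noindent\textbf{Sweeps.}\quad
Choose a safe region $I_y\ni y$ for each $y\in C$; it is contained in $C$. Let $U$ be a
heavy region that touches a connected set $Y\subseteq C$. To \emph{sweep} $U$ over $Y$
means to apply Lemma~\ref{lem:absorb} to all $I_y$ with $y\in Y$, in an order in which
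each touches the current region. The result $U'$ contains $U$ and these $I_y$, and lies
in the union of $U$ and their envelopes. It has two further properties.
\begin{description}
\item[(A)] $N(U')$ contains the same walls as $N(U)$, and at most as many non-walls.
Each vertex of $N(U')\setminus N(U)$ lies in $N(I_y)$ for some $y\in Y$.
\item[(B)] If a long set $T$ avoids $N[U]$ and $d(T,Y)\ge3$, then $T$ avoids $N[U']$.
\end{description}
Property (A) holds because envelopes contain no walls. For (B), note that vertices of
$C\cap N[I_y]$ are within distance $2$ of $y$. So by (A), $T$ avoids the neighbourhood
of every intermediate region. If one application of the lemma added a vertex of $T$, it
would therefore add all of $T$. But $T$ lies in no envelope.

Every long set $P$ has a \emph{seed}, constructed as follows. Order $P$ so that every
vertex but the first has an earlier neighbour. Start with the envelope of the first
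vertex. As long as the current region $U$ is light, take the next vertex $y$. Replace
$U$ by $I_y^*$ if $U\subseteq I_y^*$, and apply Lemma~\ref{lem:absorb} otherwise. Since
$P$ is long, we reach a heavy region $U$. It meets $P$, lies in
$\bigcup_{y\in P}I_y^*$, and satisfies $|U|\le2W$ and $|N(U)|\le2k$. Each wall in $N(U)$
lies in $N(I_y)$ for some $y\in P$. Sweeping the seed over $C$ gives:
\begin{description}
\item[(C)] If $P\subseteq C$ is long, then $N(C)$ contains at most $2k$ walls, and each
of them has a neighbour in $C$ within distance $1$ of $P$.
\end{description}

The next lemma compares the boundary of a segment of $C$, which has two ends, with the
boundary obtained by sweeping this segment. The comparison leaves no room for a third
end or for a lateral exit.

\begin{lemma}\label{lem:claw}
There is a constant $r$ with the following property. Let $Y\subseteq C$ be connected,
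let $\ell\in\{2,3\}$, and let $x_1,\dots,x_\ell\in C$ have distance exactly $r$ from $Y$
and pairwise distance at least $2r+3$. Then $\ell=2$. Moreover, there are a region $F$
and a connected set $Y'\subseteq F\cap C$ such that $N(F)\subseteq N(Y')$, $F$ contains
every non-wall of $N(Y)$, and $F\subseteq\bigcup\{I_y^*\mid d(y,Y)\le r\}$.
\end{lemma}

\begin{proof}
Let $P_j$ be a walk of $r$ steps from $Y$ to $x_j$. Let $P_j[s,t]$ be the vertex set of
its steps $s+1,\dots,t$. The vertices of $P_j[s,t]$ have distance between $s$ and $t$
from $Y$, and different walks have distance at least $3$.

\smallskip\noindent\emph{Disjoint corridors.}
Let $U_0$ be a seed of $P_1[0,2]$, and let $w$ be the number of walls in $N(U_0)$. A
vertex occurs in at most two steps of $P_j$, so at most $4k$ steps meet $N(U_0)$. By
Lemma~\ref{lem:metric}, only $O(1)$ consecutive steps lie inside $U_0$. Hence, for large
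$r$, there are $2\le s_j<e_j$ such that $P_j[s_j,e_j]$ avoids $N[U_0]$ and $e_j-s_j$
exceeds any prescribed constant.

Obtain $U^0$ by sweeping $U_0$ over $Y\cup\bigcup_jP_j[0,s_j]$. For $j=1,\dots,\ell$,
obtain $U^j$ by sweeping $U^{j-1}$ over $P_j[s_j,e_j]$ in the order of the walk. Put
$V_j=U^j\setminus N[U^{j-1}]$. These sets contain no walls, avoid $N[U^0]$, and do not
touch each other. We have $N(V_j)\subseteq N(U^j)\cup N(U^{j-1})$. So $|N(V_j)|\le4k$,
and all walls in $N(V_j)$ lie in $N(U_0)$. By (B), $P_j[s_j+3,e_j]\subseteq V_j$.

\smallskip\noindent\emph{A segment of each corridor.}
Fix $j$. For $s_j+3<t\le e_j-5$, a \emph{$t$-cut} is a set $D\subseteq V_j$ that
contains $P_j[s_j+3,t]$ and does not touch $P_j[t+3,e_j]$. Its \emph{order} is
$|N(D)\cap V_j|$, which is at least $1$. Stop the $j$th sweep after $P_j[s_j,t]$ and
intersect the current region with $V_j$. By (A) and (B), this gives a $t$-cut of order
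at most $2k-w$.

Let $D_t$ be inclusion-minimal among the $t$-cuts of minimum order. For $t<t'$, the set
$D_t\cap D_{t'}$ is a $t$-cut and $D_t\cup D_{t'}$ is a $t'$-cut. Submodularity in
$G[V_j]$ therefore gives $D_t\subseteq D_{t'}$. Choose $4kK+2$ values of $t$, at least
$5$ apart, for which $D_t$ has the same order $c_j$. Let $t_j$ be the largest of them.
For consecutive chosen values $t<t'$, consider the component of
$D_{t'}\setminus N[D_t]$ that contains the long set $P_j[t+3,t']$.

These $4kK+1$ components are disjoint, and none lies in a light region. If a vertex of
a light region $X$ is adjacent to one of them, that component meets $N(X)$. So a
non-wall is adjacent to at most $K$ of them. Hence one component $R_j$ is adjacent to
no non-wall of $N(V_j)$. Its neighbourhood consists of at most $2c_j$ non-walls and at
most $w$ walls. As $2c_j+w\le K$, the set $R_j$ is a heavy region.

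\smallskip\noindent\emph{Counting the boundary.}
Choose $a$ with $c_a$ minimal. Sweep $R_a$ over $Y\cup\bigcup_jP_j[0,t_j]$, and call the
result $U$. Each set $P_j[t_j+3,e_j]$ avoids $N[R_a]$, so by (B) it avoids $N[U]$. Thus
$U\cap V_j$ is a $t_j$-cut, and $|N(U)\cap V_j|\ge c_j\ge c_a\ge1$ for every $j$. By (A),
$N(U)$ has at most $2c_a$ non-walls. It follows that $\ell=2$ and that all non-walls of
$N(U)$ lie in $V_1\cup V_2$.

The connected set $U^0$ meets $U$ and avoids $N(U)$, so $U^0\subseteq U$. Hence $U$
contains all non-walls of $N[U^0]$, in particular those of $N(Y)$ and of $N(U_0)$. Put
$F=U\cup U^2$. A vertex of $N(U)\setminus U^2$ is a wall of $N(R_a)$ and so lies in
$N(U^2)$. Therefore $N(F)\subseteq N(U^2)\setminus U$, and $F$ is a region. Let $Y'$ be
the union of the $I_y$ for $y\in Y\cup P_1[0,e_1]\cup P_2[0,e_2]$. A vertex of
$N(U^2)\setminus U$ is a wall of $N(U_0)$ or is not in $N(U_0)$. It is adjacent to $Y'$,
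in the first case by the construction of the seed and in the second by (A).
\qed
\end{proof}

\begin{lemma}\label{lem:line}
The graph $\Gamma$ admits a map $f$ to a path or cycle $\mathcal P$ as in
Proposition~\ref{prop:fat}, with $a=O(1)$. Every $x\in C$, except for those in two sets
of diameter $O(1)$, lies in a set $Y$ of diameter $O(1)$ that satisfies the hypothesis
of Lemma~\ref{lem:claw} with $\ell=2$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ has a $(2r+3)$-fat claw whose paths end in $x_1,x_2,x_3$. Replace
its edges by steps. Stop the $j$th walk at its first vertex at distance $r$ from $x_j$.
The resulting connected set contradicts Lemma~\ref{lem:claw}. So
Proposition~\ref{prop:fat} applies.

Let $r'$ be a sufficiently large constant. Suppose that $\mathcal P$ is a cycle of
length at least $4r'$, or a path whose ends are at distance at least $r'$ from $f(x)$.
This excludes only vertices from two sets of diameter $O(1)$. Take the two subpaths of
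length $r'$ that leave $f(x)$ in opposite directions. Pull them back to walks in $G[C]$
from $x$ to vertices $x_1$ and $x_2$, such that the image of each walk stays within
distance $O(1)$ of its subpath, independently of $r'$. Then each walk has distance at
least $2r+3$ from the end of the other. Stop the $j$th walk at its first vertex at
distance $r$ from $x_j$, and let $Y$ be the union of the two walks.
\qed
\end{proof}

\subsection{Clusters}

For the sets $Y$ of Lemma~\ref{lem:line}, the region $F$ of Lemma~\ref{lem:claw} has
size at most $LW$ for a constant $L\ge1$, by Lemmas~\ref{lem:cover}
and~\ref{lem:metric}. We fix this $L$.

A \emph{fill} at level $i$ is a region $F$ of size at most $L2^i$ that contains a
connected set $Y$ of safe vertices with $N(F)\subseteq N(Y)$. We call $Y$ a \emph{base}
of $F$. Every safe region is a fill. Let $Z_i$ be the set of vertices that lie in no
fill at level $i$. Then $Z_i\subseteq\Theta_i$ and
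\[
V=Z_{-1}\supseteq Z_0\supseteq\dots\supseteq Z_h=\emptyset ,
\]
where the last equality follows from (S2). The definitions involve no choices and refer
only to the connected component of a vertex. So every isomorphism between components
of $G$ preserves the sets $Z_i$. The \emph{clusters} of level $i$ are the components of
$G-Z_i$.

\begin{lemma}\label{lem:cluster}
Every cluster $E$ of level $i$ satisfies $|N(E)|=O(1)$. If $E$ is not small, then it is
the union of the fills with a base in one component $C$ of $G-\Theta_i$, and
$N(E)\subseteq N(C)$.
\end{lemma}

\begin{proof}
For a component $C$ of $G-\Theta_i$, let $\widehat C$ be the union of the fills with a
base in $C$. It is connected, contains $C$, and satisfies
$N(\widehat C)\subseteq N(C)\subseteq\Theta_i$. By Lemmas~\ref{lem:claw}
and~\ref{lem:line}, every non-wall of $N(\widehat C)$ is adjacent to one of the two
exceptional sets. These have $O(1)$ unsafe neighbours by Lemmas~\ref{lem:sparse}
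and~\ref{lem:metric}. The walls are bounded by (C) if $C$ is long, and by the same two
lemmas otherwise. So $|N(\widehat C)|=O(1)$.

Choose an inclusion-maximal $\widehat C\subseteq E$. Starting from $U=\widehat C$, we
enlarge $U$ while keeping it connected with $N(U)\subseteq N(C)$. If $U\ne E$, some fill
$F\not\subseteq U$ touches $U$. Its base $Y$ lies in a component $C'\ne C$ of
$G-\Theta_i$ and avoids $N(U)$. If $Y$ did not touch $U$, then $U$ would avoid $N(F)$.
This would give $\widehat C\subsetneq F\subseteq\widehat{C'}$, contrary to maximality.
So $Y\subseteq U$, and therefore $N(U\cup F)\subsetneq N(U)$. Hence we reach $E$ by
adding $O(1)$ fills, and $|N(E)|=O(1)$.

If some fill $F$ is added, it meets $N(C)$. Since $C$ does not touch $C'$, it avoids
$N(F)$, so $C\subseteq F$. Then $\widehat C$ and $E$ are small by
Lemma~\ref{lem:cover}.
\qed
\end{proof}

Let $T_i$ be the graph on $Z_i$ in which two vertices are adjacent if they are adjacent
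in $G$ or are neighbours of a common cluster of level $i$. In particular $T_{-1}=G$.

\begin{lemma}\label{lem:degree}
Let $|X|=O(2^i)$ and $|N(X)|=O(1)$. Then every $x\in X\cap Z_i$ has degree $O(1)$ in
$T_i$.
\end{lemma}

\begin{proof}
A cluster adjacent to $x$ lies in $X$ or meets $N(X)$. So every neighbour of $x$ in
$T_i$ lies in $N[X]$ or in the neighbourhood of one of $O(1)$ clusters. Apply
Lemmas~\ref{lem:sparse} and~\ref{lem:cluster}.
\qed
\end{proof}

A cluster $E$ of level $i$ is \emph{new} if it meets $Z_{i-1}$; otherwise it is also a
cluster of level $i-1$. For a new cluster let $J_E=T_{i-1}[E\cap Z_{i-1}]$. These graphs
are the components of $T_{i-1}-Z_i$. By Lemma~\ref{lem:degree}, a constant $\kappa$
bounds the degree in $T_{i-1}$ of every vertex that lies in a region of size at most
$L2^i$. This includes the vertices of $J_E$. A \emph{hub} of $E$ is a vertex of $N(E)$
that has more than $\kappa$ neighbours in $J_E$ with respect to $T_{i-1}$. Thus hubs
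are walls of level $i$.

A graph is a \emph{linear $\beta$-band} if its vertices can be listed as
$v_1,\dots,v_s$ such that consecutive vertices have distance at most $\beta$, and the
indices of adjacent vertices differ by at most $\beta$. A \emph{cyclic $\beta$-band} is
defined in the same way with indices modulo $s$.

\begin{lemma}\label{lem:band}
There is a constant $\beta$ such that, for every new cluster $E$, the graph $J_E$ is a
linear or cyclic $\beta$-band, and every hub has a neighbour in every ball of radius
$\beta$ of $J_E$.
\end{lemma}

\begin{proof}
If $E$ is small, $J_E$ is connected and has $O(1)$ vertices by Lemma~\ref{lem:sparse}.
So let $E=\widehat C$ with $C$ of large diameter, and take $f$ from
Lemma~\ref{lem:line}.

Let $F,F'$ be touching fills with bases $Y,Y'\subseteq C$. Bases have diameter $O(1)$ by
Lemma~\ref{lem:metric}. We claim that $d(Y,Y')=O(1)$, and may assume that $Y$ and $Y'$
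do not touch. Then $Y'$ avoids $N(F)$. So either $Y'\subseteq F$, or $Y'$ does not touch
$F$. In the second case $F$ avoids $N(F')$, and so $Y\subseteq F\subseteq F'$. By
symmetry let $Y'\subseteq F$. A shortest path in $G[C]$ from $Y'$ to $N[Y]$ stays in the
small set $N[F]$, and the claim follows from Lemma~\ref{lem:metric}.

Extend $f$ to $E$: for $z\in E\setminus C$, choose a fill that contains $z$ and has a
base in $C$, and give $z$ the value of a vertex of that base. By the claim, adjacent
vertices of $E$ have images at distance at most a constant $b$, and each fill with a
base in $C$ has an image of diameter $O(1)$.

For every vertex $q$ of $\mathcal P$ there is a connected small set $E_q\subseteq E$
such that
\begin{itemize}
\item $E_q$ contains all vertices whose image is within distance $b$ of $q$,
\item $f(E_q)$ lies within distance $O(1)$ of $q$,
\item $E_q$ meets $E_{q'}$ if $q$ and $q'$ are adjacent, and
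\item every wall of $N(E)$ has a neighbour in $E_q$.
\end{itemize}
To obtain it, take a $d$-ball of large constant radius around a vertex with image near
$q$. Make it connected by adding steps, and add all fills whose base meets the result.
Smallness follows from Lemmas~\ref{lem:cover} and~\ref{lem:metric}, and the last item
from (C). Each $E_q$ contains $O(1)$ vertices of $J_E$.

List the vertices of $J_E$ in the order of their images along $\mathcal P$. For
consecutive vertices $v,v'$, the union of the $E_q$ with $q$ between $f(v)$ and $f(v')$
is connected. Its vertices in $J_E$ have images near $f(v)$ or $f(v')$, so there are
$O(1)$ of them. Hence $v$ and $v'$ have distance $O(1)$ in $J_E$.

Now let $v,v'$ be adjacent in $J_E$. If they are adjacent in $G$, their indices differ
by $O(1)$. Otherwise they are neighbours of a cluster $E'\subseteq E$ of level $i-1$.
Take a path from $v$ to $v'$ through $E'$. One arc of $\mathcal P$ from $f(v)$ to
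$f(v')$ lies within distance $b$ of its image. If a vertex $z$ of $J_E$ has its image on
this arc, then $E_{f(z)}$ touches $E'$ and contains $z\notin E'$, so it meets $N(E')$.
Thus $f(z)$ is near the image of one of $O(1)$ vertices, and there are $O(1)$ such $z$.
So $J_E$ is a band.

Finally, for a vertex $z$ of $J_E$, the connected set $E_{f(z)}$ contains $z$ and a
neighbour of each hub. This gives the last assertion.
\qed
\end{proof}

\section{Updating the Hierarchy}

For each level we keep $O(1)$ oracles for $G$. Their predicates include the sets
$\Omega,\Theta,Z$ of this level and the preceding one. We keep two copies of each
oracle, so that both the old and the new state are available during an update. Let $G'$
result from $G$ by inserting or deleting an edge $uv$. Primes refer to $G'$.

\begin{lemma}\label{lem:update}
The set $\bigcup_i(Z_i\sd Z'_i)$ has $O(\log^3 n)$ vertices. All sets
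$\Omega_i,\Theta_i,Z_i$ can be updated in amortized time $O(\log^5 n)$.
\end{lemma}

\begin{proof}
We treat the three sequences one after another, each in increasing order of $i$. We
count a vertex at the first level at which its membership differs. At the preceding
level it then belongs to the set in both graphs, and hence to
$\Theta_{i-1}\cap\Theta'_{i-1}$.

Three of the relevant properties of a vertex $z$ have the following form: $z$ lies in a
region $X$ of size at most $2^i$, or at most $L2^i$, that satisfies an MSO condition.
These are the properties of not being a wall, of being safe by (S1), and of lying in a
fill. A witness $X$ is valid in both graphs if it avoids a set $\Delta$. For the first
two properties $\Delta=\{u,v\}$, and for the third
$\Delta=\{u,v\}\cup(\Theta_i\sd\Theta'_i)$. By Lemmas~\ref{lem:cover}
and~\ref{lem:sparse}, the regions of size at most $L2^i$ that meet $\Delta$ contain
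$O(|\Delta|)$ vertices of $\Theta_{i-1}$ in total, and likewise in $G'$. We list these
vertices and test each by a minimization query.

It remains to consider (S2). Let $\Delta=\{u,v\}\cup(\Omega_i\sd\Omega'_i)$. Suppose
that $I$ satisfies (S2) at level $i$ in $G$ but not in $G'$. We distinguish two cases.

\smallskip\noindent
Case (i). Some $s\in N(I)$ is not a wall of $G'$. Then $s\in\Delta$. For each such $s$,
fix a light region $X$ of $G'$ that contains it. In $G$, the set $X$ has at most $K+1$
neighbours, and $I$ lies in $X$ or contains one of them. Different sets $I$ are
disjoint. So all the sets $I$ belonging to $s$ have a small union.

\smallskip\noindent
Case (ii). $N(I)\subseteq\Omega'_i$. Every component of $G-\Omega_i$ that has
neighbourhood $N(I)$ and avoids $\Delta$ is a component of $G'-\Omega'_i$ with the same
neighbourhood. So either $I$ meets $\Delta$, or some component with neighbourhood $N(I)$
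meets $\Delta$ and at most $K$ do not. There are $O(|\Delta|)$ such sets $I$.

\smallskip
By Lemma~\ref{lem:sparse} and symmetry, (S2) changes for $O(|\Delta|)$ vertices of
$\Theta_{i-1}\cap\Theta'_{i-1}$. To find them, we store in separate predicates which
vertices of $\Theta_{i-1}$ satisfy (S1) and which satisfy (S2). In (S2), the set $I$ is
determined by $z$, and all conditions except $|I|\le2^i$ are expressible in MSO. So an
existence, a minimization and a maximization query find a wrong entry if there is one.
We repeat this until none is left.

At each level we also test the vertices whose membership changed at the preceding
level. Summing over the levels, $O(\log n)$ vertices change in the sequence $\Omega$.
Consequently $O(\log^2n)$ change in $\Theta$, and $O(\log^3n)$ in $Z$. Each level uses
$O(\log^3n)$ oracle operations.
\qed
\end{proof}

\section{Naming Bands}

We keep one dictionary, implemented by search trees, that gives distinct positive
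integers as \emph{names} to strings and to tuples of $O(1)$ integers. A name is assigned
on first use and is then kept. Objects are compared by their names, and strings of
names lexicographically. Put $\tau=\log^5n\log^*n$.

\subsection{Runs and Least Rotations}

Consider a directed graph with $O(n)$ nodes, called \emph{states}. Each state has a
letter and at most one successor. The \emph{run} from a state follows the successors.

\begin{lemma}\label{lem:runs}
The following operations take time $O(\tau)$: inserting or deleting an isolated state;
changing a letter or a successor; deciding whether a run is finite and, if so, returning
its string and its last state; deciding whether a state lies on a cycle and, if so,
finding the next state at which a lexicographically least rotation of the string of the
cycle begins.
\end{lemma}

\begin{proof}
Omit one arc of every cycle, and reinsert it when that cycle is broken. Store the
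resulting forest in top trees~\cite{AHLT05}, keeping the strings of the path clusters by
Proposition~\ref{prop:strings}. With $O(\log n)$ concatenations we can change the
forest, obtain the string of a path, or find a given position on a path.

For rotations we use significant suffixes, as in~\cite{INIBT16}. With each concatenated
string $w$ we keep $O(\log n)$ candidate suffixes such that, for every infinite string
$x$, the longest nonempty suffix $v$ of $w$ that minimizes $vx$ is a candidate. For
$w=w_1w_2$ we start with the candidates of $w_2$ and the strings $vw_2$ for candidates
$v$ of $w_1$. We sort them by length and repeatedly compare neighbours $v,v'$, where
$|v|<|v'|$.

If they have a mismatch, we discard the larger one. If $v$ is a prefix of $v'$ and
$|v'|<2|v|$, we discard $v$. To justify this, write $v'=pv$. Then $v=pv''$ for a nonempty
suffix $v''$. Put $y=v''x$. If $py\le y$, then $ppy\le py$, so $v'$ is at least as good
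as $v$. Otherwise $v''$ is better than $v$. After $O(\log n)$ comparisons, each remaining
candidate is at least twice as long as its predecessor. So a concatenation costs
$O(\log^4n\log^*n)$. Taking $x=www\cdots$ shows that the leftmost least rotation of $w$
begins at a candidate, and we find it by comparing these rotations.
\qed
\end{proof}

\subsection{Codes of Clusters}

Fix a level $i$. Suppose that the repetition-free tuples of bounded length over
$Z_{i-1}$ carry integer labels, and that two vertices are adjacent in $T_{i-1}$ exactly
if they occur together in a tuple with nonzero label. Let $E$ be a new cluster and
$\bar s$ an ordering of $N(E)$. The structure $\mathcal B(E,\bar s)$ consists of the
vertices of $J_E$, the tuple $\bar s$, and all tuples with nonzero label that meet
$J_E$. Isomorphisms must preserve the labels and the distinguished tuple.

\begin{lemma}\label{lem:code}
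There is a data structure that, given a vertex of $E$ and $\bar s$, computes in
amortized time $O(\tau)$ an integer $\code(E,\bar s)$. Two codes are equal if and only
if the structures are isomorphic, even if the codes were computed at different times. A
batch of $\delta$ changes to the labels, to $Z_{i-1}$ and to $Z_i$ takes amortized time
$O(\delta\tau)$.
\end{lemma}

\begin{proof}
Distances now refer to $J=J_E$. Let $\rho$ be a constant that is large compared to
$\beta$.

\smallskip\noindent\emph{States.}
A state is a tuple $(P,Q,\Pi,\bar a)$. Here $P$ and $Q\ne\emptyset$ are disjoint vertex
sets of $J$ whose union has diameter at most $\rho$, and $\Pi$ is a nonempty set of
orderings of $Q$. The tuple $\bar a$ consists of distinct vertices outside $J$, each
with a neighbour within distance $\rho$ of $Q$. Every vertex also has a \emph{tag},
which is $0$ except during a query.

Put $Q^+=N_J(Q)\setminus P$. For $\pi\in\Pi$ and an ordering $\pi^+$ of $Q^+$, write down
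$|Q|$, $|Q^+|$, the tags of $Q$ in the order $\pi$, and the sorted list of all tuples
with nonzero label that meet $Q$ and whose entries in $J$ lie in $Q\cup Q^+$, together
with their labels. An entry is written as its position in $\pi$, $\pi^+$ or $\bar a$ if
it has one, and as its tag otherwise. The \emph{letter} of the state is the least of
these descriptions. Let $\Pi^+$ be the set of all $\pi^+$ that attain it for some
$\pi\in\Pi$. The successor is $(Q,Q^+,\Pi^+,\bar a)$, provided that this is a state.

We store the states of all new clusters of level $i$ by Lemma~\ref{lem:runs}. The
vertices of $J$ have bounded degree and the definitions are local. So each vertex lies
in the set $Q$ of $O(1)$ states, and a batch of $\delta$ changes affects $O(\delta)$
states.

At the start of a query, the oracle lists up to $\kappa+1$ neighbours in $J$ of each
vertex of $\bar s$. Let $\bar a$ be the subsequence of hubs. We consider only states
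with this $\bar a$, and we include the positions of the hubs in the code. Every other
vertex of $\bar s$ is tagged with its position, which changes $O(1)$ states of $J$. All
temporary changes are undone after the query.

\smallskip\noindent\emph{Complete runs.}
The run from $(\emptyset,\{x\},\{(x)\},\bar a)$ goes through the spheres around $x$. Call
it \emph{complete} if it ends with $Q^+=\emptyset$. The string of a complete run is
invariant under isomorphisms. Conversely, it determines $\mathcal B(E,\bar s)$. Indeed,
going backwards from the last state, we can choose one ordering of each sphere such
that consecutive orderings attain the letters. The entries in $J$ of a tuple with
nonzero label form a clique, so they lie in two consecutive spheres. Hence the letters
list all these tuples in consistent coordinates.

In a linear $\beta$-band the run from $v_1$ is complete. To see this, let $v_a$ and $v_b$
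with $a<b$ lie in the same sphere. A shortest path from $v_1$ to $v_b$ contains a vertex
$y$ whose index is within $\beta$ of $a$. So $y$ has distance at most $\beta^2$ from
$v_a$, and therefore also from $v_b$. Thus spheres have diameter at most $2\beta^2$. The
condition on $\bar a$ holds by Lemma~\ref{lem:band}.

Call $x$ a \emph{start} if its first $\rho'$ spheres have diameter at most $\rho$, where
$\rho'$ is a constant large compared to $\rho$. Every complete run begins at a start. If
$x$ is far from the ends of a linear band, or lies in a long cyclic band, then its
sphere of radius $\rho'$ has vertices far away on both sides of $x$. So a band has $O(1)$
starts. Being a start is a local property. We keep it as a predicate and list the starts
in $E$ with the oracle. If one of them has a complete run, the code is given by the
least name of the string of such a run.

\smallskip\noindent\emph{Cyclic bands with a given state.}
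If there is no complete run, then $J$ is a cyclic band with $s>\rho$ vertices. The code
records that we are in this case. We first name the structure together with a given
tuple $\bar x$ of $O(1)$ vertices of $J$.

Remove from $J$ the ball of radius $\beta^2$ around $x_1$, and then all components but
the largest. The ball contains $\beta$ consecutive vertices, so no edge jumps over it.
All vertices whose index differs from that of $x_1$ by more than $\beta^3+\beta^2$ remain
in one component. So we have removed $O(1)$ vertices. What remains is a linear band with
the hub property of Lemma~\ref{lem:band}, for a constant $\beta'$ that depends only on
$\beta$. We choose $\rho$ large enough for $\beta'$ as well.

For each ordering of the removed vertices, treat them as further tagged boundary
vertices, tag the remaining entries of $\bar x$, and use complete runs as above. Add an
explicit description of the labelled tuples and the entries of $\bar x$ that were lost
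by the removal. The least name obtained characterizes $(\mathcal B(E,\bar s),\bar x)$.

For a state $\sigma=(P,Q,\Pi,\bar a)$, do this for every enumeration $\bar x$ of
$P\cup Q$, append a description of $\sigma$ in terms of positions in $\bar x$, and take
the least name. This gives, in time $O(\tau)$, a name $c(\sigma)$ that characterizes
$(\mathcal B(E,\bar s),\sigma)$ up to isomorphism.

\smallskip\noindent\emph{Choosing the state.}
Consider a cycle of states. If $x\in Q$ in one of them, each neighbour of $x$ lies in
$Q$ in the preceding, the same, or the following state. So the cycle visits every vertex
of $J$. Hence there are $O(1)$ cycles, and all are found among the states at one
arbitrary vertex.

Let $\sigma_0,\sigma_1,\dots$ be the successive states of a cycle at which a least
rotation begins. The definition of $\sigma_{j+1}$ from $\sigma_j$ is invariant, so
$c(\sigma_j)$ determines $c(\sigma_{j+1})$. The sequence of these names is also
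periodic. Call the cycle \emph{good} if the sequence has at most $B$ different values,
for a constant $B$ fixed below. The first $B+1$ terms decide this and, for a good cycle,
include all values. The code is given by the least value over all good cycles. It is
invariant and determines the structure. It remains to show that a good cycle exists.

Unroll $J$ into a two-way infinite linear band with vertices $\tilde v_j$,
$j\in\mathbb Z$. For large $t$, let $Q_t$ be the set of vertices of positive index at
distance $t$ from $\tilde v_0$. As above, $Q_t$ has diameter at most $2\beta^2$, and
$Q_{t+1}=N(Q_t)\setminus Q_{t-1}$. Since $s>\rho$, three consecutive sets project
injectively to $J$. The projections therefore give an infinite run, which enters a
cycle.

Let $\sigma$ be the state at time $t$ on this cycle. The set $Q_t\cup\dots\cup Q_{t+\ell}$
is an interval of indices, up to $O(1)$ vertices near its ends. Choose the least $\ell$
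for which its size exceeds $s$ by a sufficiently large constant. Then its projection
covers all vertices of $J$ and all tuples of the structure. Two of its vertices have
the same projection only if one is in the first $O(1)$ layers and the other in the last
$O(1)$ layers. The infinite string read from $\sigma$ determines $\ell$. By the backward
choice of orderings, it also determines the labelled structure on these layers. Given
this, there are $O(1)$ possibilities for the identifications, and for $\sigma$, whose
sets $P$ and $Q$ are projections from these first and last layers. Let $B$ bound the
total number of possibilities. All the states $\sigma_j$ read the same infinite string,
so this cycle is good.
\qed
\end{proof}

\section{Maintaining Isomorphism Types}

We allow vertex colours, which are positive integers of $O(\log n)$ bits and must be
preserved by isomorphisms. They play no role in the definition of the sets $Z_i$.

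We define labels $\lambda_i(\bar s)$ for repetition-free nonempty tuples $\bar s$ over
$Z_i$. At level $-1$, a single vertex is labelled with its colour, both orderings of an
edge with $1$, and every other tuple with $0$. For $i\ge0$ apply Lemma~\ref{lem:code} to
the labels $\lambda_{i-1}$. Let $M_i(\bar s)$ be the sorted string of the numbers
$\code(E,\bar s)$, with repetitions, over all new clusters $E$ of level $i$ whose
neighbourhood is the set of entries of $\bar s$. Put $\lambda_i(\bar s)=0$ if
$\lambda_{i-1}(\bar s)=0$ and $M_i(\bar s)$ is empty. Otherwise let $\lambda_i(\bar s)$
be the name of the pair formed by $\lambda_{i-1}(\bar s)$ and the name of $M_i(\bar s)$.

By induction, a tuple over $Z_i$ has a nonzero label exactly if it lists a single
vertex, an edge, or the neighbourhood of a cluster of level $i$. So these tuples have
bounded length and define $T_i$, as Lemma~\ref{lem:code} requires.

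A component $H$ of $G$ is a new cluster at exactly one level $i$. Its \emph{signature}
is the pair $(i,\code(H,\varepsilon))$, where $\varepsilon$ is the empty tuple.

\begin{lemma}\label{lem:correct}
Two components are isomorphic if and only if they have the same signature.
\end{lemma}

\begin{proof}
An isomorphism preserves the sets $Z_j$ and, by induction, all codes and labels.
Conversely, equal signatures give a bijection between the vertices in $Z_{i-1}$ of the
two components that preserves $\lambda_{i-1}$. Let $\alpha$ be such a bijection for some
level $j\ge0$. By the definition of $\lambda_j$, it preserves $\lambda_{j-1}$ and $M_j$.
Fix one ordering $\bar s$ of each neighbourhood of a new cluster of level $j$. Match the
new clusters at $\bar s$ with those at $\alpha(\bar s)$ so that codes agree. The
resulting isomorphisms extend $\alpha$ to $Z_{j-1}$. The extension preserves
$\lambda_{j-1}$, because a tuple with nonzero label lies in $Z_j$ or belongs to the
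structure of exactly one new cluster. At level $-1$ we obtain an isomorphism of the
components.
\qed
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $k$ there is a deterministic data structure for a coloured graph on $n$
vertices, initially edgeless, whose treewidth never exceeds $k$. It is initialized in
time $O(n\log^{10}n)$. In amortized time $O(\log^{10}n)$ it inserts or deletes an edge,
changes a colour, or decides whether the components of two given vertices are
isomorphic.
\end{theorem}

\begin{proof}
We maintain the hierarchy by Lemma~\ref{lem:update}. For each level we keep the
structure of Lemma~\ref{lem:code} and the tuples with nonzero label, indexed by their
vertices. Each $M_i(\bar s)$ is stored both as a string and as a search tree with
subtree sizes. So we can insert or delete a code, and name the new string, in time
$O(\tau)$. In the edgeless graph $\Omega_0=\Theta_0=Z_0=\emptyset$, and initialization is
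immediate. For a query, the oracles find the least $i$ for which the component avoids
$Z_i$. We then compare signatures.

Consider an update of an edge $uv$, or of the colour of a vertex $u=v$. Let
$\Delta=\{u,v\}\cup\bigcup_i(Z_i\sd Z'_i)$ and $\delta=|\Delta|=O(\log^3n)$. Call a new
cluster of level $i$, in $G$ or in $G'$, \emph{affected} if it meets $\Delta$ or has a
neighbour in $Z_i\sd Z'_i$. An unaffected cluster occurs in both graphs, with the same
neighbourhood, the same incident edges, and the same colours and levels of its vertices.
By induction its codes are unchanged.

A vertex of $Z_i\sd Z'_i$ lies in a fill of one of the two graphs. In the other graph
this set has at most $K+1$ neighbours. By Lemma~\ref{lem:degree}, the vertex has degree
$O(1)$ in each of $T_{i-1},T_i,T'_{i-1},T'_i$ that contains it. So it is adjacent to
$O(1)$ new clusters and occurs in $O(1)$ tuples with nonzero label at these levels. In
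particular there are $O(\delta)$ affected clusters at each level. The oracles list one
vertex and the neighbourhood of each.

Suppose that a tuple over $Z_i\cap Z'_i$ changes its label $\lambda_i$. Then it lists the
updated edge or vertex, or the neighbourhood of a cluster of level $i$, in $G$ or $G'$,
that meets $\Delta$. Hence $O(\delta)$ labels change at each level, with a constant
independent of $i$.

First we compute, in the old structures, the codes of all affected clusters of $G$, and
delete them from the strings $M_i$. Then, for $i=0,\dots,h$, we pass the changes of
$\lambda_{i-1}$, $Z_{i-1}$ and $Z_i$ to the structure of Lemma~\ref{lem:code}. We insert
the codes of the affected clusters of $G'$ at level $i$. Finally, we recompute or delete
$\lambda_i(\bar s)$ whenever $\lambda_{i-1}(\bar s)$ or $M_i(\bar s)$ has changed, or
$\bar s$ meets $Z_i\sd Z'_i$. The total time is $O(h\delta\tau)=O(\log^9n\log^*n)$.

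After every $n$ operations we rebuild everything, including the dictionary, by setting
the colours and inserting the at most $kn$ edges. This changes the amortized time by a
constant factor. It keeps the number of names and of string operations polynomial in $n$,
as Proposition~\ref{prop:strings} requires.
\qed
\end{proof}

\begin{corollary}\label{cor:main}
Within the same bounds one can maintain whether two graphs of treewidth at most $k$,
connected or not, are isomorphic. One can also decide whether an automorphism of the
current graph maps a given vertex $x$ to a given vertex $y$.
\end{corollary}

\begin{proof}
For the first claim, add to each graph a vertex of a fresh colour that is adjacent to
all its vertices. Apply Theorem~\ref{thm:main} with $k+1$ to the disjoint union. For the
second claim we may assume that $x$ and $y$ have the same colour. Give $x$ a fresh
colour, compute the signature of its component, and restore the colour. Do the same for
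$y$ with the same fresh colour, without a rebuild in between, and compare the
signatures.
\qed
\end{proof}

If $x$ has a colour of its own, the components of $x$ and $y$ are isomorphic exactly if
they are equal. So the $\Omega(\log n)$ lower bound for dynamic connectivity in
forests~\cite{PD06} applies, and Theorem~\ref{thm:main} is optimal up to the exponent of
the logarithm.

\section{Open Problems}

A gap remains between $\Omega(\log n)$ and $O(\log^{10}n)$. It would also be desirable to
have a worst-case bound and a moderate dependence on $k$. Our hierarchy relies on small
vertex separators, and we do not know whether isomorphism can be maintained in
polylogarithmic time for graphs of bounded rank-width or for planar graphs.

\end{document}
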